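\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{setup}[thm]{Setup}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
\newcommand{\bV}{\mathbb V}
\newcommand{\Qbar}{\overline{\mathbb Q}_p}
\newcommand{\mO}{\mathcal O}
\newcommand{\mE}{\mathcal E}
\newcommand{\mM}{\mathcal M}
\newcommand{\mV}{\mathcal V}
\newcommand{\mW}{\mathcal W}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
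\DeclareMathOperator{\ad}{ad}
\newcommand{\FIsoc}{\textbf{F-Isoc}}

\begin{document}
\title{Finiteness of $p$-adic representations without a crystalline hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field with $p$ odd, and let $U$ be the complement of a relative normal crossings divisor in a smooth proper scheme over $\mO_K$. We show that for $r\le p-2$ there are, up to twist, only finitely many geometrically absolutely irreducible $\bZ_{p^f}$-local systems of rank $r$ on $U_K$. No crystalline or de Rham hypothesis is made, and finiteness persists when $K$ ranges over all its finite extensions. The bound on the rank is optimal: for every $r\ge p-1$, some curve with good reduction carries uncountably many such local systems. The proof attaches a tame overconvergent $F$-isocrystal to every such local system of small rank and then applies the finiteness theorem of Abe and Esnault.
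\end{abstract}

\maketitle

\section{Introduction}

We work throughout in the following situation. All representations are continuous.

\begin{setup}\label{setup}
Let $p$ be an odd prime and let $K\subset \bar K=\Qbar$ be a finite extension of $\bQ_p$, with uniformizer $\pi$, residue field $k=\bF_q$ and absolute Galois group $G_K$. Let $X$ be a smooth proper $\mO_K$-scheme with geometrically connected fibers, let $S\subset X$ be a relative normal crossings divisor, and put $U=X\setminus S$ and $\Gamma=\pi_1(U_{\bar K})$.
\end{setup}

\begin{thm}\label{main}
In Setup \ref{setup}, let $L$ be an algebraic extension of $\bQ_p$ and let $r<[L(\zeta_p):L]$. For instance, $L$ may be any unramified extension and $r\le p-2$.
\begin{enumerate}
\item Up to twisting by characters of $G_K$, there are at most $N_r(U_k)$ geometrically absolutely irreducible representations $\pi_1(U_K)\to\GL_r(L)$. If $L/\bQ_p$ is finite, there are also only finitely many such representations $\pi_1(U_K)\to \GL_r(\mO_L)$, up to isomorphism over $\mO_L$ and twist.
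\item If $L/\bQ_p$ is finite, there are only finitely many isomorphism classes of semisimple arithmetic representations $\Gamma\to\GL_r(L)$.
\end{enumerate}
\end{thm}

Here \emph{geometrically absolutely irreducible} means that the restriction to $\Gamma$ is irreducible over $\Qbar$; nothing is asked of the residual representation. A semisimple representation of $\Gamma$ is \emph{arithmetic} if its isomorphism class has finite orbit under $G_K$. This holds whenever it extends to $\pi_1(U_{K'})$ for some finite $K'/K$. The integer $N_r(U_k)$ counts the irreducible tame overconvergent $F$-isocrystals of rank $r$ on $U_k$, up to constant twists. It depends only on $r$ and the special fiber.

For unramified coefficients the range $r\le p-2$ is the best possible, and good reduction cannot be dropped.

\begin{thm}\label{sharp}
Let $p$ be an odd prime.
\begin{enumerate}
\item For every $r\ge p-1$ there are $K$ and a curve $(X,S)$ as in Setup \ref{setup} with uncountably many geometrically absolutely irreducible representations $\pi_1(U_K)\to\GL_r(\bZ_p)$ that are pairwise non-isomorphic on $\Gamma$. For $r\ge p$ one may take $K=\bQ_p$ and $U=\mathbb P^1\setminus\{0,\pm1,\infty\}$. For $r=p$ one may also require the residual representations to be geometrically absolutely irreducible.
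\item Let $p\ge5$. A hyperbolic curve $C$ over $K$ has potentially good reduction if and only if $\pi_1(C_{\bar K})$ has only finitely many semisimple arithmetic representations in $\GL_2(\bQ_p)$, up to isomorphism.
\end{enumerate}
\end{thm}

Krishnamoorthy, Yang and Zuo \cite[Theorem 1.2]{KYZ1} proved the finiteness in Theorem \ref{main}(1) for $K$ unramified, $L=\bQ_{p^f}$ and $r\le p-2$, under two further hypotheses: the representation is log crystalline, and its residual representation is geometrically absolutely irreducible. In \cite{KYZ2} they traded the rank bound and the residual hypothesis for a bound on the Hodge--Tate weights. The strongest earlier result known to us is due to Liu and Yang \cite[Theorem 1.2]{LY26}, who allow all ranks, all weights and ramified fields. All three theorems concern log crystalline representations. Theorems \ref{main} and \ref{sharp} show that, for $\bZ_{p^f}$-coefficients, this hypothesis can be deleted exactly when $r\le p-2$.

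Part (2) of Theorem \ref{main} is an analog over $p$-adic fields of a theorem of Litt \cite{Lit21} over finitely generated fields. Litt's proof uses a Frobenius element at a prime other than $p$, which is not available here, and Theorem \ref{sharp} shows that his statement fails over $p$-adic fields in large rank. In ranks $r\le p-2$, part (2) also gives \cite[Conjecture 5.3(2)]{KYZ1}, understood up to twist and for geometrically absolutely irreducible representations.

The proof starts from Petrov's theorem that our representations are de Rham up to twist. Small rank then excludes wild inertia at every closed point, as in a classical argument of Serre and Tate \cite{ST68}. The main step is to show that this pointwise condition produces a tame overconvergent $F$-isocrystal, although no logarithmic structure along $S$ is given. The last step, recovering the local system from the isocrystal, follows Liu and Yang. The paper is arranged as follows.
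\begin{itemize}
\item Section \ref{sec:prelim} states the results that we quote.
\item Section \ref{sec:proof} proves Theorem \ref{main}, by way of a finiteness theorem valid in all ranks.
\item Sections \ref{sec:rank} and \ref{sec:bad} prove the two parts of Theorem \ref{sharp}.
\item Section \ref{sec:question} records what remains open for ramified coefficients.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Blowing up strata of $S$ does not change $U$, so we assume that $S$ has simple normal crossings. A $\Qbar$-local system $\bV$ on $U_K$ is defined over a finite extension $E/\bQ_p$. The words \emph{de Rham} and \emph{semistable} refer to the underlying $\bQ_p$-local system.

Let $V$ be a de Rham $E$-representation of $G_K$. It becomes semistable over a finite Galois extension $K'$ \cite{Ber02}. The inertia group of $K$ acts linearly, through a finite quotient, on the free $K'_0\otimes E$-module $D_{\mathrm{st},K'}(V)$. This action is the \emph{inertial type} of $V$. It is trivial exactly when $V$ is semistable. It commutes with Frobenius, so its characteristic polynomials lie in $E[T]$. The kernel of the inertial type and a Frobenius lift topologically generate an open subgroup of $G_K$, so $V$ becomes semistable over a \emph{totally ramified} finite extension.

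\begin{defn}
A local system $\bV$ on $U_K$ is \emph{tamely semistable} if it is de Rham and, at every closed point $x\in U_K$, the inertial type of $\bV_x$ is trivial on wild inertia.
\end{defn}

This property is preserved by finite extensions of $K$. We shall use it in the following form.
\begin{itemize}
\item[$(*)$] If $\bV$ is tamely semistable and $\bV_x$ becomes semistable over a Galois extension of $K(x)$ whose inertia group is a $p$-group, then $\bV_x$ is semistable.
\end{itemize}

\begin{thm}[Petrov {\cite{Pet23}}]\label{petrov}
If a $\Qbar$-local system on $U_K$ is geometrically irreducible, then its twist by some character $G_K\to\Qbar^\times$ is de Rham.
\end{thm}

For a de Rham local system $\bV$, let $D_{\dR}(\bV)$ be the algebraic connection on $U_K$ constructed in \cite{DLLZ23}, and put $\mV=D_{\dR}(\bV)\otimes_{K\otimes E}\bar K$. This is a connection on $U_{\bar K}$ of the same rank as $\bV$. It is unchanged when $K$ or $E$ is enlarged.

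\begin{thm}[Diao--Lan--Liu--Zhu {\cite[Theorems 1.1 and 1.7]{DLLZ23}}]\label{dllz}
The functor $\bV\mapsto\mV$ commutes with tensor operations, and $\mV$ is regular along $S$ with rational exponents. For $x\in U(\bar K)$, the comparison isomorphism $\bV_x\otimes_{\Qbar}B_{\dR}\cong\mV_x\otimes_{\bar K}B_{\dR}$ identifies
\[\bV_x^{\Gamma}\otimes B_{\dR}=H^0_{\dR}(U_{\bar K},\mV)\otimes B_{\dR}.\]
\end{thm}

Indeed, the geometrically constant local system $\bV^\Gamma\subset\bV$ gives one inclusion, and the de Rham comparison theorem shows that the dimensions agree.

Let $\mathfrak Z$ be a semistable (for example, smooth) $p$-adic formal scheme over $\mO_K$, with its canonical log structure. Its \emph{Shilov points} are the fraction fields of the completed local rings at the generic points of $\mathfrak Z_k$. A local system on the generic fiber is \emph{semistable on} $\mathfrak Z$ if it is associated with a finite locally free $F$-isocrystal $\mE$ on the absolute log crystalline site of $\mathfrak Z/p$.

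\begin{thm}\label{semistable}
Let $\bV$ be a $\bZ_p$-local system on the generic fiber of $\mathfrak Z$.
\begin{enumerate}
\item \textup{(Du--Liu--Moon--Shimizu \cite[Theorem 1.1]{DLMS}, Guo--Yang \cite[Theorem 1.1]{GY24}.)} The following are equivalent: $\bV$ is semistable on $\mathfrak Z$; it is semistable at every Shilov point; it is semistable at every classical point.
\item \textup{(Morita \cite{Mor14}, Ohkubo \cite{Ohk13}.)} If $\bV$ is de Rham, it becomes semistable over a finite extension of each Shilov point.
\item \textup{(\cite[\S\S3.5--3.6]{DLMS}.)} For semistable $\bV$, the isocrystal $\mE$ is functorial in $\bV$ and compatible with \'etale pullback. Its value on $\mathfrak Z$ is the connection $D_{\dR}(\bV)$.
\end{enumerate}
\end{thm}

By (1), semistability on $\mathfrak Z$ can be tested at the classical points that specialize into a dense open subset of $\mathfrak Z_k$.

Write $\FIsoc^\dagger(U_k)$ for the category of overconvergent $F$-isocrystals with $\Qbar$-coefficients, taken with respect to the $q$-power Frobenius. Tameness is defined in \cite[1.2]{AE19}. An object is tame if, locally on $X_k$, it extends to a log $F$-isocrystal after extracting prime-to-$p$ roots of the equations of the components of $S_k$. For a connection $\mV$ on $U_{\bar K}$, let $\mV^\dagger$ be its restriction to the strict neighborhoods of the tube $]U_k[$.

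\begin{thm}[Baldassarri--Chiarellotto {\cite{BC94}}]\label{bc}
Suppose that $\mV$ is regular along $S$ with rational exponents and that $\mV^\dagger$ is overconvergent. Then $H^0_{\dR}(U_{\bar K},\mV)\to H^0_{\mathrm{rig}}(U_k,\mV^\dagger)$ is bijective.
\end{thm}

For curves this follows from Christol's transfer theorem \cite{Chr84}. Part (2) of the next theorem rests on the Langlands correspondences of Lafforgue and Abe.

\begin{thm}[Abe, Abe--Esnault]\label{abe}\leavevmode
\begin{enumerate}
\item \textup{(\cite[Lemma 6.1]{Abe18}, \cite[Remark 4.6]{AE19}.)} Every rank one object of $\FIsoc^\dagger(U_k)$ has a positive tensor power that is constant.
\item \textup{(\cite[Corollary 4.3]{AE19}.)} The number $N_r(U_k)$ of irreducible tame objects of rank $r$ in $\FIsoc^\dagger(U_k)$, up to twists by constant rank one objects, is finite.
\end{enumerate}
\end{thm}

\section{The proof}\label{sec:proof}

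The bound on the rank enters only through the following lemma.

\begin{lem}\label{smallrank}
Let $\bV$ be a geometrically irreducible $\Qbar$-local system of rank $r$ on $U_K$. Suppose that its traces on $\Gamma$ lie in a field $L\supset\bQ_p$ with $r<[L(\zeta_p):L]$. Then a twist of $\bV$ by a character of $G_K$ becomes tamely semistable over a totally ramified finite extension of $K$.
\end{lem}

\begin{proof}
By Theorem \ref{petrov} we may assume that $\bV$ is de Rham. Let it be defined over a finite Galois extension $E/\bQ_p$. Replacing $L$ by $L\cap E$ does not decrease $[L(\zeta_p):L]$, so assume $L\subset E$.

For $\tau\in\Gal(E/L)$, the local systems $\bV$ and $\bV^\tau$ have the same character on $\Gamma$. Hence $\bV^\tau\cong\bV\otimes\chi_\tau$, where $\chi_\tau=\Hom_\Gamma(\bV,\bV^\tau)$ is a character of $G_K$. It is de Rham, being contained in $\bV^\vee\otimes\bV^\tau$. Pass to a totally ramified extension over which $\bigoplus_\tau\chi_\tau$ is semistable.

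Let $x$ be a closed point, let $g$ be an element of wild inertia at $x$, and let $P\in E[T]$ be its characteristic polynomial in the inertial type of $\bV_x$. Replacing $\bV$ by $\bV^\tau$ replaces $P$ by $P^\tau$, while twisting by $\chi_\tau$ does not change $P$. So $P\in L[T]$. The roots of $P$ are $p$-power roots of unity, and a nontrivial one has degree at least $[L(\zeta_p):L]>\deg P$ over $L$. All the roots are therefore $1$. As $g$ acts with finite order, it acts trivially.
\end{proof}

The lemma reduces the first part of Theorem \ref{main} to the next statement, in which the rank and the coefficients are arbitrary.

\begin{thm}\label{allranks}
In Setup \ref{setup}, fix $r\ge1$. Consider all geometrically irreducible, tamely semistable $\Qbar$-local systems of rank $r$ on $U_{K'}$, where $K'$ runs through the totally ramified finite extensions of $K$. Their restrictions to $\Gamma$ fall into at most $N_r(U_k)$ isomorphism classes.
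\end{thm}

We first pass from points to smooth models. Descending semistability from a cover that works at the Shilov points is the strategy of \cite{GY24}; here $(*)$ makes the descent immediate.

\begin{lem}\label{generic}
Let $\bV$ be tamely semistable on $U_K$, and let $Z$ be a smooth $\mO_K$-scheme of finite type whose generic fiber is open in $U_K$. There is an integer $m$ prime to $p$ such that $\bV$ is semistable on the formal completion of $Z$ over $K_m=K(\pi^{1/m})$.
\end{lem}

\begin{proof}
By Theorem \ref{semistable}(2) and Krasner's lemma, there is a finite Galois extension $M$ of the function field $K(U)$ such that $\bV$ is semistable at every place of $M$ above a generic point of $Z_k$. By Epp's theorem \cite{Epp73}, there is a finite Galois extension $K'/K$ such that the normalization $Y$ of $Z'=Z_{\mO_{K'}}$ in $MK'$ has generically reduced special fiber. Put $G=\Gal(MK'/K'(U))$. The ramification index of $Y\to Z'$ along each component of the special fiber is $1$, so the inertia group of that component in $G$ is a $p$-group.

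Choose an open subscheme of $Z'$ containing the generic points of the special fiber, over which the following hold:
\begin{itemize}
\item $Y$ is smooth over $\mO_{K'}$, and $Y\to Z'$ is \'etale on generic fibers;
\item an element of $G$ that fixes a geometric point of the special fiber of $Y$ lies in the inertia group of the component through that point.
\end{itemize}
By Theorem \ref{semistable}(1), $\bV$ is semistable on the completion of $Y$ over this open set.

Let $x$ be a classical point specializing into the open set, and let $y\in Y$ lie above it. Then $\bV_x$ is semistable over $K'(y)$. The inertia group of the Galois extension $K'(y)/K'(x)$ is a subgroup of $G$ fixing the specialization of $y$, so it is a $p$-group. By $(*)$, $\bV_x$ is semistable. By Theorem \ref{semistable}(1), $\bV$ is semistable on the completion of all of $Z'$.

Let $m$ be the prime-to-$p$ part of the ramification index of $K'/K$. By Abhyankar's lemma, the inertia group of $K'K_m/K_m$ is a $p$-group. If $x$ is a classical point of the completion of $Z$ over $K_m$, then $\bV_x$ is semistable over $K'K_m(x)$, hence semistable by $(*)$. Apply Theorem \ref{semistable}(1) once more.
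\end{proof}

We next construct a Frobenius structure near the boundary. A \emph{chart} is a smooth affine $\mO_K$-scheme $Z=\Spec R$ with \'etale coordinates $t_1,\dots,t_d$ and an integer $0\le a\le d$. Put
\[t=t_1\cdots t_a,\qquad Z^+=\Spec R[y]/(ty-\pi),\qquad Z_\lambda=\{|t|\ge\lambda\}\subset\widehat Z_K .\]
The completion $\widehat Z^+$ is semistable, with generic fiber $Z_{|\pi|}$. Let $\phi$ be the $\mO_K$-linear lift to $\widehat Z$ of the $q$-power Frobenius with $\phi^*t_i=t_i^q$ for all $i$. The isomorphism $\theta$ in the following proof is a version of the Hyodo--Kato isomorphism \cite{HK94}; for related constructions see \cite{GY24,DY25}.

\begin{lem}\label{local}
Let $\bV$ be a local system that is semistable on $\widehat Z^+$. For $\lambda<1$ close to $1$ there is a horizontal isomorphism $\Psi\colon\phi^*D_{\dR}(\bV)\to D_{\dR}(\bV)$ over $Z_\lambda$, functorial in $\bV$, with the following properties.
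\begin{enumerate}
\item The pair $(D_{\dR}(\bV),\Psi)$ on $Z_\lambda$ extends to a bundle on $\widehat Z_K$ with a Frobenius structure and a connection with logarithmic poles along $t=0$.
\item Over $Z_1$, the map $\Psi$ is defined for any Frobenius lift, is independent of the coordinates, and is compatible with \'etale pullback. The maps for two lifts correspond under the Taylor isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1: a bundle on a tube.} Let $P=\widehat Z\times\widehat{\mathbb A}^1_y$, with the log structure given by the normal crossings divisor $u=0$, where $u=ty$. The map $\sigma=(\phi,\,y\mapsto y^q)$ is a log Frobenius lift with $\sigma^*u=u^q$. The equation $u=\pi$ defines an exact closed immersion $\widehat Z^+\to P$.

Let $\mE$ be the log $F$-isocrystal of $\bV$. By Dwork's trick it is convergent. Explicitly, let $T$ be a fine log $p$-adic formal scheme, flat and of finite type over $\mO_K$, with a log morphism from its reduced special fiber to $Z_k^+$. After composition with a large power of Frobenius, this morphism extends to $T/p$. Evaluating $\mE$ gives a bundle on $T_K$, and the Frobenius structure of $\mE$ makes it independent of the power.

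Apply this to the standard models of the affinoids $\{|u|^j\le|\pi|\}\subset P_K$ for $j\ge1$. We obtain a bundle $\mM$ on the tube $\{|u|<1\}$, with an integrable log connection $\nabla$ over $K$ and a horizontal isomorphism $\Phi\colon\sigma^*\mM\to\mM$. By Theorem \ref{semistable}(3), the restriction of $(\mM,\nabla)$ to $u=\pi$ is $D_{\dR}(\bV)$.

\emph{Step 2: the restriction to $y=0$.} Let $\mM_0=\mM|_{y=0}$, a bundle on $\widehat Z_K$. We have
\[\Omega^1_P(\log)=\Omega^1_Z(\log t)\oplus\mO\,d\log u,\]
and $\sigma$ respects this decomposition. The first component of $\nabla$ gives $\mM_0$ a log connection, and $\Phi$ restricts to a horizontal isomorphism $\Phi_0\colon\phi^*\mM_0\to\mM_0$. The second component, $\nabla(u\partial_u)$, induces an endomorphism $N$ of $\mM_0$ with $N\Phi_0=q\,\Phi_0\,\phi^*N$. The $j$-th coefficient $c_j$ of the characteristic polynomial of $N$ therefore satisfies $c_j=q^j\phi^*c_j$. Taking supremum norms gives $c_j=0$ for $j\geq 1$. So $N$ is nilpotent.

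\emph{Step 3: comparing $u=0$ with $u=\pi$.} Fix $\lambda<1$. For $\epsilon\le\lambda$, the tube contains $Z_\lambda\times\{|u|\le\epsilon\}$. For small $\epsilon$, identify the bundle $\mM$ on this product with the pullback of $\mM_0$, compatibly with restriction to $u=0$, and write
\[\nabla(u\partial_u)=u\partial_u+N+\sum_{i\ge1}A_iu^i .\]
There is a unique formal series $\theta=1+\sum_{j\ge1}\theta_ju^j$ with $\nabla(u\partial_u)\circ\theta=\theta\circ(u\partial_u+N)$. It is given by
\[(j+\ad N)\,\theta_j=-\sum_{i=1}^jA_i\theta_{j-i},\qquad \theta_0=1.\]
Since $N$ is nilpotent, $\|(j+\ad N)^{-1}\|\le C|j|^{-C}$ for a constant $C$. The norms $\|A_i\|$ and $|j!|^{-1}$ grow at most geometrically, hence so does $\|\theta_j\|$. After shrinking $\epsilon$, the series $\theta$ converges to an isomorphism from the pullback of $\mM_0$ to $\mM$ on $Z_\lambda\times\{|u|\le\epsilon\}$.

The submodule $\theta(\mM_0)$ of the $u$-adic completion of $\mM$ consists of the sections killed by a power of $\nabla(u\partial_u)$. It is thus stable under the first component of $\nabla$ and under $\Phi\circ\sigma^*$. It follows that $\theta$ is canonical, is horizontal in the $Z$-direction, and satisfies
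\[\theta=\Phi\circ\sigma^*\theta\circ\Phi_0^{-1}.\]
This identity shows that $\theta$ converges to an isomorphism on $Z_{\lambda^{1/q}}\times\{|u|\le\epsilon^{1/q}\}$. Iterate until $\epsilon^{1/q^n}\ge|\pi|$, and set $u=\pi$. The result is an isomorphism of connections $\theta_\pi\colon\mM_0\to D_{\dR}(\bV)$ over $Z_{\lambda^{1/q^n}}$. Let $\Psi$ be the transport of $\Phi_0$ along $\theta_\pi$. This proves (1), and every step is functorial in $\bV$.

For (2), note that over $t\ne0$ the log formal scheme $P$ is the product of $\widehat Z\setminus\{t=0\}$ with the log $u$-line. There $\mM$, $\mM_0$ and $\theta$ do not involve the coordinates and are compatible with \'etale pullback. Any Frobenius lift $\phi$ may be used, with $\sigma=(\phi,u\mapsto u^q)$. Two such maps $\sigma$ agree on $u$. They are therefore compared by the Taylor series in the $Z$-direction, which $\theta$ respects.
\end{proof}

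\begin{prop}\label{isocrystal}
If $\bV$ is a tamely semistable $\Qbar$-local system on $U_K$, then $\mV^\dagger$ underlies a tame object of $\FIsoc^\dagger(U_k)$.
\end{prop}

\begin{proof}
Cover $X$ by finitely many charts $Z$ with $S\cap Z=\{t=0\}$. Choose $m$ prime to $p$ that satisfies Lemma \ref{generic} for $U$ and for the smooth locus of every $Z^+$. Put $\varpi=\pi^{1/m}$. The field $K_m=K(\varpi)$ has residue field $k$, and we work over it with the uniformizer $\varpi$.

The local system $\bV$ is semistable on the completion of $U$ over $K_m$. Lemma \ref{local}(2), for charts with $a=0$, makes $D_{\dR}(\bV)$ on $]U_k[$ a convergent $F$-isocrystal. Call its Frobenius structure $\Psi$. We must show that $\Psi$ overconverges.

For a chart $Z$ of our cover, let $Z'$ be the chart over $\mO_{K_m}$ obtained by adjoining $t_i'=t_i^{1/m}$ for $i\le a$. Then $Z'^+$ is defined by $t'y'=\varpi$, and it maps to $Z^+$ by $y=y'^m$. This map sends the smooth locus of the special fiber into the smooth locus of $Z^+$. So $\bV$ is semistable at all classical points specializing into a dense open subset of $Z_k'^+$. By Theorem \ref{semistable}(1), it is semistable on $\widehat Z'^+$.

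Lemma \ref{local} now gives a Frobenius structure $\Psi'$ on the pullback of $D_{\dR}(\bV)$ to $Z'_\lambda$, for some $\lambda<1$. By part (2) of that lemma, $\Psi'$ is the pullback of $\Psi$ over $Z'_1$. The map $Z'_\lambda\to Z_{\lambda^m}$, taken over $K_m$, is finite \'etale and commutes with the Frobenius lifts. The trace of $\Psi'$, divided by the degree, is therefore an extension of $\Psi$ to a strict neighborhood of $Z_1$. The same applies to $\Psi^{-1}$.

A connection with a Frobenius structure on a strict neighborhood is overconvergent, again by Dwork's trick (see \cite[2.5.7]{Ber96}). We thus obtain an overconvergent $F$-isocrystal on $U_k$ with coefficients in $K_m$. By Lemma \ref{local}(1) it extends logarithmically on each Kummer cover $Z'_k$, so it is tame. By functoriality $\Psi$ commutes with the coefficient field $E$, so it passes to $\mV^\dagger$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{allranks}]
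Proposition \ref{isocrystal} attaches to each $\bV$ in the theorem a tame object $\mV^\dagger\in\FIsoc^\dagger(U_k)$ of rank $r$. By Theorem \ref{abe}(2), it suffices to show that $\mV^\dagger$ is irreducible, and that its class up to constant twists determines $\bV|_\Gamma$. Both arguments are those used by Liu and Yang \cite[Theorem 1.1]{LY26} in the log crystalline case.

Suppose that $\mW\subset\mV^\dagger$ is a subobject of rank $b$ with $0<b<r$. By Theorem \ref{abe}(1), $(\det\mW)^{\otimes n}$ is generated by a horizontal section $s$ for some $n\ge1$. By Theorem \ref{bc}, $s$ is an algebraic horizontal section of $(\bigwedge^b\mV)^{\otimes n}$. At a point $x\in U(\mO_{\bar K})$ we have $s_x=w^{\otimes n}$, where $w$ generates $\bigwedge^b\mW_x$. Let $\Gamma$ act $B_{\dR}$-linearly on $\bV_x\otimes B_{\dR}=\mV_x\otimes B_{\dR}$. By Theorem \ref{dllz} it fixes $w^{\otimes n}$. It therefore preserves the line through $w$, and hence the subspace
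\[\mW_x\otimes B_{\dR}=\{v: v\wedge w=0\}.\]
This contradicts the absolute irreducibility of $\bV|_\Gamma$.

Suppose next that $\mV_1^\dagger$ is a constant twist of $\mV_2^\dagger$. Then $(\mV_1^\vee\otimes\mV_2)^\dagger$ has a nonzero horizontal section, which is algebraic by Theorem \ref{bc}. Theorem \ref{dllz}, applied over a field over which both local systems are defined, gives $\Hom_\Gamma(\bV_1,\bV_2)\ne0$. By irreducibility, $\bV_1|_\Gamma\cong\bV_2|_\Gamma$.
\end{proof}

To let $K$ vary we bound the Galois orbits. The idea of doing so is Litt's \cite{Lit21}; we give a direct proof.

\begin{lem}\label{periods}
Fix $r\ge1$ and a finite extension $E/\bQ_p$. There is an open subgroup of $G_K$ that fixes the class of every semisimple arithmetic representation $\Gamma\to\GL_r(E)$.
\end{lem}

\begin{proof}
Enlarge $K$ so that $U(K)\ne\emptyset$; then $G_K$ acts continuously on $\Gamma$. Let $\mathcal R$ be the set of all representations $\Gamma\to\GL_r(\mO_E)$. Since $\Gamma$ is topologically finitely generated, for each $n$ their reductions modulo $p^n$ factor through one finite quotient. In particular, the intersection $\Gamma_1$ of their kernels modulo $p$ is open and characteristic. So is the closure $\Gamma_2$ of $[\Gamma_1,\Gamma_1]\Gamma_1^p$.

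Give $\prod_{\rho\in\mathcal R}M_r(\mO_E)$ the $p$-adic topology, so that $\Gamma$ maps to it continuously. Let $B$ be the closed $\mO_E$-subalgebra generated by $\Gamma$ and the elements $(\gamma-1)/p$ for $\gamma\in\Gamma_1$. The group $G_K$ acts on $B$ by permuting $\mathcal R$. The image of $\Gamma_1$ lies in $1+pB$, so that of $\Gamma_2$ lies in $1+p^2B$.

Let $g$ belong to the open subgroup of $G_K$ acting trivially on $\Gamma/\Gamma_2$. Then $g$ fixes the generators of $B$ modulo $pB$, so $(g-1)B\subset pB$. On the torsion-free, $p$-adically separated module $B^*=\Hom_{\mO_E}(B,\mO_E)$ we therefore have $g=1+pA$ for an endomorphism $A$.

For a prime $\ell$, the operator $1+g+\dots+g^{\ell-1}$ has the form $\ell(1+pA')$, because $p$ is odd. It is injective, so a vector of $B^*$ fixed by $g^\ell$ is fixed by $g$. The same holds for every power of $g$, and by induction every $g$-periodic vector is fixed. Apply this to the trace of an arithmetic representation $\rho\in\mathcal R$, viewed as an element of $B^*$. A semisimple representation is determined by its trace, which proves the lemma.
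\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(1) By Lemma \ref{smallrank} and Theorem \ref{allranks}, the representations in question have at most $N_r(U_k)$ distinct restrictions to $\Gamma$. Two with the same restriction differ by the character $\Hom_\Gamma(\rho_1,\rho_2)$ of $G_K$. Suppose that $L/\bQ_p$ is finite. The $\mO_L$-span of $\rho(\Gamma)$ contains $p^nM_r(\mO_L)$ for some $n$, so $\rho$ has finitely many stable lattices up to scaling. This gives the integral statement.

(2) Let $\rho$ be a semisimple arithmetic representation in $\GL_r(L)$. Let $\rho_1$ be an irreducible constituent of $\rho\otimes\Qbar$, of dimension $r_1$, and let $L_1$ be generated over $L$ by its traces. It suffices to show that there are finitely many possible $\rho_1$.

All conjugates of $\rho_1$ over $L$ occur in $\rho$, so
\[r_1[L_1:L]\le r<[L(\zeta_p):L]\le[L_1(\zeta_p):L_1]\,[L_1:L].\]
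Thus $r_1<[L_1(\zeta_p):L_1]$. Moreover $\rho_1$ is arithmetic, and it can be realized over an extension of $L$ of degree at most $r$. The compositum $E$ of all such extensions is finite over $\bQ_p$. By Lemma \ref{periods} there is a finite extension $K_1/K$, independent of $\rho$, such that $G_{K_1}$ fixes the class of $\rho_1$. We may assume that $U(K_1)\ne\emptyset$, so that $\pi_1(U_{K_1})=\Gamma\rtimes G_{K_1}$.

By Schur's lemma, the intertwining operators define a continuous homomorphism $G_{K_1}\to\PGL_{r_1}(E)$. It lifts to $\GL_{r_1}(\Qbar)$ by Tate's theorem $H^2(G_{K_1},\bQ/\bZ)=0$ \cite[\S6]{Ser77}. So $\rho_1$ extends to $\pi_1(U_{K_1})$. Lemma \ref{smallrank} and Theorem \ref{allranks}, applied over $K_1$, leave finitely many possibilities for $\rho_1$.
\end{proof}

\section{Finiteness fails in every rank $r\ge p-1$}\label{sec:rank}

The examples come from topological covers of a finite cover with bad reduction. Such covers are the ones that define Andr\'e's tempered fundamental group \cite{And03}.

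For a smooth connected curve $C$ over $K$, let $|C|$ be the Berkovich space of its smooth compactification. It is locally contractible and homotopy equivalent to a finite graph \cite{Brk90}. If the compactification has good reduction, then $H^1(|C|,\bZ)=0$. Finite topological covers of $|C|$ are finite \'etale, hence algebraic. A fixed closed point splits completely in all of them, so their fields of constants have bounded degree. Therefore $\pi_1(C)$ surjects onto the profinite completion of $\pi_1(|C|)$, and the geometric fundamental group has open image.

In particular, a class $h\in H^1(|C|,\bZ)$ and an element $\alpha\in1+p\bZ_p$ define a character $\alpha^h$ of $\pi_1(C)$. It is geometrically trivial only if $\alpha=1$ or $h=0$.

Now let $(X,S)$ be a curve as in Setup \ref{setup}, and let $Y\to U_K$ be a connected finite \'etale Galois cover with group $G$. Put $H=H^1(|Y|,\bQ_p)$. For a subgroup $G'\subset G$ we have $|Y/G'|=|Y|/G'$, so
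\[H^{G'}=H^1(|Y/G'|,\bQ_p),\qquad\text{and in particular}\qquad H^G=0 .\]

\begin{lem}\label{deform}
Let $W\colon G\to\GL_r(\bZ_p)$ be geometrically absolutely irreducible, and suppose that $(H\otimes\End W)^G\ne0$. Then there are uncountably many geometrically absolutely irreducible representations $\pi_1(U_K)\to\GL_r(\bZ_p)$ that are congruent to $W$ modulo $p$ and pairwise non-isomorphic on $\Gamma$.
\end{lem}

\begin{proof}
Let $\Lambda$ be the group of automorphisms of the universal topological cover of the analytic curve that lift elements of $G$. It is an extension of $G$ by the finitely generated free group $F=\pi_1(|Y|)$. A finite index subgroup $F'\subset F$ that is normal in $\Lambda$ defines a Galois cover of $U_K$ with group $\Lambda/F'$. So $\pi_1(U_K)$ surjects onto $\widehat\Lambda$, and $\Gamma$ has open image.

With rational coefficients, the Hochschild--Serre spectral sequence gives
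\[H^1(\Lambda,\End W)=(H\otimes\End W)^G\ne0,\qquad H^2(\Lambda,\End W)=0 .\]
The $\bQ_p$-scheme $\Hom(\Lambda,\GL_r)$ is therefore smooth at $W$, of dimension greater than $r^2-1$. Its $\bQ_p$-points near $W$ take values in $\GL_r(\bZ_p)$, are congruent to $W$ modulo $p$, and extend to $\widehat\Lambda$. They are geometrically absolutely irreducible, since this is an open condition. Conjugacy classes have dimension at most $r^2-1$, so these points represent uncountably many classes. Two of them that agree on $\Gamma$ differ by a character of the finite quotient of $\widehat\Lambda$ by the image of $\Gamma$. Hence uncountably many classes remain distinct on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1) for $r=p-1$]
Choose $n\ge5$ prime to $p$ such that $X_1(n)$ has at least two supersingular points in characteristic $p$. Let $U=Y_1(n)$. Take $K$ containing $\zeta_p$, with all supersingular points rational over $k$. Let $Y\to U_K$ classify bases of the $p$-torsion with Weil pairing $\zeta_p$. It is geometrically connected, with group $G=\SL_2(\bF_p)$.

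Let $B\subset G$ be a Borel subgroup. The compactification of $Y/B$ has a semistable model whose special fiber is two copies of $X_1(n)_k$ crossing at the supersingular points \cite{DR73}. So $H^B\ne0$. We have $H^G=0$ and $\operatorname{Ind}_B^G1=1\oplus\mathrm{St}$, where $\mathrm{St}$ is the Steinberg representation. Hence $\mathrm{St}$ occurs in $H$.

Let $W$ be the cuspidal representation of $\GL_2(\bF_p)$, of dimension $p-1$, attached to the Teichm\"uller character $\omega$ of $\bF_{p^2}^\times$. Its character takes values in $\bZ_p$. Its restriction to the mirabolic subgroup is absolutely irreducible and defined over $\bQ$, so $W$ can be realized over $\bQ_p$, and thus over $\bZ_p$. It remains absolutely irreducible on $G$, because $\omega$ has order $p+1>2$ on the elements of norm one.

The unipotent radical of $B$ acts on $W$ by the sum of its $p-1$ nontrivial characters, and these form two orbits under $B$. So $\End_B(W)$ has dimension $2$, while $\End_G(W)$ has dimension $1$. Thus $\mathrm{St}$ occurs in $\End W$. As $\mathrm{St}$ is self-dual, Lemma \ref{deform} applies.
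\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1) for $r\ge p$]
Let $n>p$ be prime to $p$, and put $f(x)=x^p(1-x)^{n-p}$. The only critical point of $f$ outside $\{0,1,\infty\}$ is the simple one $x=p/n$. Its critical value $c$ is a nonzero element of $p\bZ_p$. The local monodromies of $f$ at $\infty$ and $c$ are an $n$-cycle and a transposition. Their product has cycles of the coprime lengths $p$ and $n-p$, so they generate $S_n$.

Pull $f$ back along the double cover $s\mapsto c(s+1)^2/4s$, which is branched over $0$ and $c$. We get a degree $n$ \'etale cover $C$ of $U_{\bQ_p}$, where $U=\mathbb P^1\setminus\{0,\pm1,\infty\}$. Let $Y$ be its Galois closure, with group $G$ and point stabilizer $G_1$. The geometric monodromy group contains $A_n$. It is $S_n$ for even $n$, since the discriminant double cover of $f$ is then branched at $\infty$, while ours is not. In all cases it is doubly transitive, as $n\ge4$.

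The curve $C$ is birational to
\[w^2=f(x)\,(f(x)-c).\]
The special fiber of this hyperelliptic model is reduced. It consists of the two lines $w=\pm f(x)$, which meet at the two points $x=0$ and $x=1$. The model is thus normal and its dual graph has a loop. So there is a nonzero class $h\in H^1(|C|,\bZ)\subset H^{G_1}$.

\emph{Case 1: $p\nmid r+1$.} Take $n=r+1$, and let $W$ be the standard representation of $G\subset S_n$, of dimension $n-1$. It is geometrically absolutely irreducible by double transitivity. Since $H^{G_1}\ne0=H^G$, it occurs in $H$. It also occurs in $\End W$, because the invariant cubic form $\sum x_i^3$ is nonzero on the hyperplane $\sum x_i=0$. Lemma \ref{deform} applies. If $r=p$, the geometric monodromy group is $S_{p+1}$, and $W$ remains absolutely irreducible modulo $p$ because $p\nmid p+1$.

\emph{Case 2: $p\mid r+1$.} Then $r>p$ and $p\nmid r$; take $n=r$. For $1\ne\alpha\in1+p\bZ_p$, let $\rho_\alpha$ be induced from the character $\alpha^h$ of $\pi_1(C)$. Its restriction to $\pi_1(Y)$ is the sum of the characters $\alpha^{gh}$ for $g\in G/G_1$. The subgroup $G_1$ is maximal and $H^G=0$, so the classes $gh$ are distinct. These $n$ characters are therefore geometrically distinct, and $\Gamma$ permutes them transitively. Hence $\rho_\alpha$ is geometrically absolutely irreducible. Its restriction to $\Gamma$ determines this set of characters, and so determines $\alpha$ up to finitely many choices.
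\end{proof}

\section{Finiteness fails for curves with bad reduction}\label{sec:bad}

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
We may enlarge $K$ freely. If $C$ has good reduction, Theorem \ref{main}(2) applies, since $2\le p-2$. Otherwise we may assume that the stable marked model of $C$ has a singular special fiber, whose components and nodes are all rational over $k$.

If the dual graph has a loop, choose $0\ne h\in H^1(|C|,\bZ)$. The representations $\alpha^h\oplus1$, for $\alpha\in1+p\bZ_p$, give uncountably many classes.

Suppose that the dual graph is a tree, and choose two of its leaves. By stability, each of these two components has positive genus or carries at least two marked points. After enlarging $K$, each has a geometrically connected double cover that is \'etale away from the marked points and split at the node. Glue these covers to the trivial double cover of the other components. Since $p$ is odd, the resulting cover is tame, and it lifts to an \'etale double cover $C'\to C$. The dual graph of the reduction of $C'$ contains two distinct paths between the two leaves, so there is a nonzero $h\in H^1(|C'|,\bZ)$.

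The representations of $\pi_1(C)$ induced from the characters $\alpha^h$ have rank $2$ and are geometrically semisimple. Each geometric isomorphism class arises from at most two values of $\alpha$. So again there are uncountably many classes.
\end{proof}

\section{A question on ramified coefficients}\label{sec:question}

Theorems \ref{main} and \ref{sharp} determine the ranks in which finiteness always holds whenever $[L(\zeta_p):L]=p-1$, and in particular for all unramified $L$. For other fields $L$ they leave open the ranks with $[L(\zeta_p):L]\le r\le p-2$. Theorem \ref{allranks} still applies there to the tamely semistable local systems, but we have not proved that the bound $r<[L(\zeta_p):L]$ is optimal.

\begin{ques}
Let $p$ be large and $L=\bQ_p(\zeta_p)$. Can a curve with good reduction have infinitely many semisimple arithmetic representations $\Gamma\to\GL_2(L)$?
\end{ques}

\begin{thebibliography}{DLLZ23}

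\bibitem[Abe18]{Abe18}
T.~Abe. Langlands program for $p$-adic coefficients and the petits camarades conjecture. \emph{J. Reine Angew. Math.}, 734:59--69, 2018.

\bibitem[AE19]{AE19}
T.~Abe and H.~Esnault. A Lefschetz theorem for overconvergent isocrystals with Frobenius structure. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.}, 52(5):1243--1264, 2019.

\bibitem[And03]{And03}
Y.~Andr\'e. \emph{Period mappings and differential equations. From $\mathbb C$ to $\mathbb C_p$}. MSJ Memoirs 12, 2003.

\bibitem[BC94]{BC94}
F.~Baldassarri and B.~Chiarellotto. Algebraic versus rigid cohomology with logarithmic coefficients. In \emph{Barsotti Symposium in Algebraic Geometry}, pages 11--50. Academic Press, 1994.

\bibitem[Ber02]{Ber02}
L.~Berger. Repr\'esentations $p$-adiques et \'equations diff\'erentielles. \emph{Invent. Math.}, 148:219--284, 2002.

\bibitem[Brk90]{Brk90}
V.~Berkovich. \emph{Spectral theory and analytic geometry over non-Archimedean fields}. Amer. Math. Soc., 1990.

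\bibitem[Brt96]{Ber96}
P.~Berthelot. Cohomologie rigide et cohomologie rigide \`a supports propres, premi\`ere partie. Pr\'epublication IRMAR 96-03, 1996.

\bibitem[Chr84]{Chr84}
G.~Christol. Un th\'eor\`eme de transfert pour les disques singuliers r\'eguliers. \emph{Ast\'erisque}, 119--120:151--168, 1984.

\bibitem[DR73]{DR73}
P.~Deligne and M.~Rapoport. Les sch\'emas de modules de courbes elliptiques. In \emph{Modular functions of one variable II}, Lecture Notes in Math. 349, pages 143--316. Springer, 1973.

\bibitem[DLLZ23]{DLLZ23}
H.~Diao, K.-W.~Lan, R.~Liu, and X.~Zhu. Logarithmic Riemann--Hilbert correspondences for rigid varieties. \emph{J. Amer. Math. Soc.}, 36:483--562, 2023.

\bibitem[DY25]{DY25}
H.~Diao and Z.~Yao. Monodromy and rigidity of crystalline local systems. arXiv:2509.19813, 2025.

\bibitem[DLMS24]{DLMS}
H.~Du, T.~Liu, Y.~S.~Moon, and K.~Shimizu. Log prismatic $F$-crystals and purity. arXiv:2404.19603, 2024.

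\bibitem[Epp73]{Epp73}
H.~Epp. Eliminating wild ramification. \emph{Invent. Math.}, 19:235--249, 1973.

\bibitem[GY24]{GY24}
H.~Guo and Z.~Yang. Pointwise criteria of $p$-adic local systems. arXiv:2409.19742, 2024.

\bibitem[HK94]{HK94}
O.~Hyodo and K.~Kato. Semi-stable reduction and crystalline cohomology with logarithmic poles. \emph{Ast\'erisque}, 223:221--268, 1994.

\bibitem[KYZ20a]{KYZ1}
R.~Krishnamoorthy, J.~Yang, and K.~Zuo. Finiteness of logarithmic crystalline representations. arXiv:2005.13472, 2020.

\bibitem[KYZ20b]{KYZ2}
R.~Krishnamoorthy, J.~Yang, and K.~Zuo. Finiteness of logarithmic crystalline representations II. arXiv:2009.00074, 2020.

\bibitem[Lit21]{Lit21}
D.~Litt. Arithmetic representations of fundamental groups, II: finiteness. \emph{Duke Math. J.}, 170:1851--1897, 2021.

\bibitem[LY26]{LY26}
Z.~Liu and J.~Yang. Geometric detection and finiteness of log crystalline local systems. arXiv:2609.26318, 2026.

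\bibitem[Mor14]{Mor14}
K.~Morita. Crystalline and semi-stable representations in the imperfect residue field case. \emph{Asian J. Math.}, 18:143--158, 2014.

\bibitem[Ohk13]{Ohk13}
S.~Ohkubo. The $p$-adic monodromy theorem in the imperfect residue field case. \emph{Algebra Number Theory}, 7:1977--2037, 2013.

\bibitem[Pet23]{Pet23}
A.~Petrov. Geometrically irreducible $p$-adic local systems are de Rham up to a twist. \emph{Duke Math. J.}, 172:963--994, 2023.

\bibitem[Ser77]{Ser77}
J.-P.~Serre. Modular forms of weight one and Galois representations. In \emph{Algebraic number fields}, pages 193--268. Academic Press, 1977.

\bibitem[ST68]{ST68}
J.-P.~Serre and J.~Tate. Good reduction of abelian varieties. \emph{Ann. of Math.}, 88:492--517, 1968.

\end{thebibliography}
\end{document}
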